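\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Frac}{Frac}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CH}{\mathrm{CH}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\sm}{\mathrm{sm}}

\begin{document}
\title{Cubics with involution and stable irrationality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every field with a discrete valuation, and in every dimension
$n\geq 2$, we construct smooth unirational cubic hypersurfaces that
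are not stably rational, and not even retract rational. This applies
to all number fields, all $p$-adic fields, $\C(t)$ and $\C((t))$. The
proof compares zero-cycles on a cubic with zero-cycles on the fixed
locus of an involution, and follows a chain of such fixed loci down
to a plane curve.
\end{abstract}

\maketitle

\section{Introduction}
A smooth cubic hypersurface of dimension $n\geq 2$ over a field $K$
is unirational as soon as it has a rational point \cite{kollar}.
Whether it has to be stably rational depends on $K$ and $n$, and
little is known when $n$ is large. Over $\C$, a very general
hypersurface of degree at least $4$ is stably irrational in every
positive dimension \cite{hotchkiss,bbpz}. For cubics with $n\geq2$
the same statement is known only when $n=3$ \cite{egs}; see
\cite{kkpy} for irrationality when $n=4$. Over $\R$, a cubic whose
real locus has two components is stably irrational, and such cubics
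exist in all dimensions. In the other direction, there are stably
rational smooth cubics over $\Q$ in all dimensions $n\geq3$ \cite{tz}.

This paper deals with the following problem. Given a field such as
$\Q_p$, $\Q(\sqrt{-1})$ or $\C((t))$, are there smooth cubic
hypersurfaces of every dimension $n\geq 2$ over it which have a
rational point and are not stably rational? We use the following form
of the usual obstruction.

\begin{defn}[compare \cite{voisin,ctp}]\label{defn decomposition}
Let $X$ be a smooth projective variety over $K$, with generic point
$\delta_X\in X(K(X))$. We say that $X$ has a \textit{decomposition of
the diagonal modulo $2$} if the class of $\delta_X$ lies in the image
of $\CH_0(X)/2\to\CH_0(X_{K(X)})/2$.
\end{defn}

Stably rational varieties, and more generally retract rational ones,
have such a decomposition. We show that the answer to the problem is
yes for every field $K$ that carries a discrete valuation. If $\pi$
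is a uniformizer and $\mathrm{char}\,K\neq 2$, then the cubic
\begin{equation}\label{eq intro}
\pi x_0^3+x_0x_1^2+x_1x_2^2+\cdots+x_nx_{n+1}^2=0
\end{equation}
is smooth, has rational points, and has no decomposition of the
diagonal modulo $2$. In any characteristic, no smooth cubic congruent
to \eqref{eq intro} modulo $\pi^2$ has such a decomposition. Thus
stably irrational unirational cubics exist in all dimensions over all
global fields and all non-archimedean local fields. Two consequences
concern complex varieties. The generic member of a very general
pencil of cubics of any dimension $n\geq2$ is not retract rational
over $\C(t)$. A very general hypersurface of bidegree $(d,3)$ in
$\PP^m\times\PP^{n+1}$ is not stably rational over $\C$ when
$m\geq 2$ and $d\geq m+2$, however large $n$ is.

The problem was studied by J.-L.~Colliot-Th\'el\`ene in \cite{ct1};
see also \cite{ct2}. He obtained cubic threefolds over certain
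$p$-adic fields, and cubics of higher dimension over iterated Laurent
series fields in which the number of variables grows with the
dimension. A.~Chatzistamatiou and M.~Levine \cite{cl} treated the
generic cubic, whose ground field also grows with the dimension. To
our knowledge, no examples of unbounded dimension were known over a
$p$-adic field, a totally imaginary number field, $\C(t)$ or
$\C((t))$.

We use the specialization method of \cite{voisin,ctp}. Proposition
\ref{prop fixed locus} is a variant, for a twisted double cover, of
the obstruction of N.~Pavic and S.~Schreieder \cite{ps}. The device
of passing to an affine chart on which one-cycles vanish appears in
the work of J.~Lange and S.~Schreieder \cite{ls}. What is new here is
the statement on which we do induction. Nontriviality of zero-cycles
does not by itself pass from a fixed locus to the ambient cubic. We
show that a stronger property does, namely that a certain hyperplane
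section fails to split in the sense of Definition \ref{defn split}.
The shape of \eqref{eq intro} allows the single coefficient $\pi$ to
supply the twist needed at every step.

In Section 2 we relate zero-cycles on a twisted double cover to
zero-cycles on its ramification divisor. Section 3 introduces split
pairs and proves the induction step, Theorem \ref{thm descent}.
Sections 4 and 5 treat cubic hypersurfaces; the main results are
Theorem \ref{thm main} and Corollary \ref{cor existence}. Cubic
bundles over $\PP^m$ are the subject of Section 6.

\textbf{Notation and conventions.}

(1) A variety is a geometrically integral quasi-projective scheme
over a field. The smooth locus of a scheme $Z$ is $Z^\sm$. There is
no restriction on the characteristic before Section 6, unless one is
stated.

(2) We write $\Ch_i(Z)=\CH_i(Z)/2$. If $L$ is an extension of the
ground field and $x\in Z(L)$, then $[x]\in\Ch_0(Z_L)$ is the class of
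$x$.

(3) For $Z$ of finite type over a field $L$, the specialization map
$$
\spe:\Ch_0(Z_{L(s)})\to\Ch_0(Z)
$$
extends a cycle to $Z\times\A^1$ and intersects with the divisor
$s=0$; see \cite[\S20.3]{fulton}. It commutes with restriction to
open subsets of $Z$, and $\spe(z_{L(s)})=z$ for $z\in\Ch_0(Z)$.

(4) Let $D$ be a prime divisor on a normal integral scheme $T$ of
finite type over a field $L$. The tame symbol of two nonzero rational
functions $g,h$ is
$$
\partial_D(g,h)=(-1)^{\ord_D(g)\ord_D(h)}
\left(h^{\ord_D(g)}/g^{\ord_D(h)}\right)\big|_D\in\kappa(D)^*.
$$
It is multiplicative in each variable. We need the two standard
reciprocity laws \cite[\S\S2--3]{rost}. If $T$ is a surface, then
\begin{equation}\label{eq surface reciprocity}
\sum_D\dv\big(\partial_D(g,h)\big)=0
\end{equation}
in the group $Z_0(T)$ of zero-cycles. If $T$ is a projective curve,
then
\begin{equation}\label{eq weil reciprocity}
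\prod_p N_{\kappa(p)/L}\big(\partial_p(g,h)\big)=1.
\end{equation}

\section{Twisted double covers}
Let $L$ be a field, let $n\geq2$, and let $f\in L[t_1,\ldots,t_n]$ be
a nonconstant polynomial. We consider the affine hypersurfaces
$$
Y^\circ=\{f=0\}\subset\A^n_L,\qquad
X^\circ=\{f+sy^2=0\}\subset\A^{n+1}_{L(s)}.
$$
Setting $y=0$ gives a closed immersion $j:Y^\circ_{L(s)}\to X^\circ$.
In characteristic different from $2$, its image is the fixed locus of
the involution $y\mapsto-y$. Because of the twist by $s$, the
zero-cycles of $Y^\circ$ survive on $X^\circ$ modulo $2$.

\begin{prop}\label{prop fixed locus}
There is a homomorphism $\rho:\Ch_0(X^\circ)\to\Ch_0(Y^\circ)$ such
that $\rho\circ j_*=\spe$.
\end{prop}

\begin{proof}
Put $B=\A^n_L\times\A^1_L$, with coordinate $s$ on the second factor.
The projection $q:X^\circ\to\A^n_{L(s)}$ is finite, and its target is
the generic fiber of $B\to\A^1_L$. For an integral closed subscheme
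$V\subset X^\circ$, take the closure of $q(V)$ in $B$ and let $T_V$
be its normalization in the function field of $V$. Then $T_V$ has
dimension $\dim V+1$ and the natural map $\varphi_V:T_V\to B$ is
finite. Let $\pr:Z_0(B)\to Z_0(Y^\circ)$ be the homomorphism that
discards all closed points outside $Y^\circ\times\{0\}$. For a closed
point $P\in X^\circ$, we set
$$
\rho(P)=\pr\,\varphi_{P*}\dv(s)\in\Ch_0(Y^\circ),
$$
and we extend $\rho$ linearly to $Z_0(X^\circ)$. If $P$ lies on
$Y^\circ_{L(s)}$, then $T_P$ is the normalization of the closure of
$P$ in $Y^\circ\times\A^1$, so $\rho(P)=\spe(P)$.

It remains to prove that $\rho(\dv(g))=0$ for every nonzero rational
function $g$ on an integral closed curve $C\subset X^\circ$. Write
$T=T_C$ and $\varphi=\varphi_C$. For a prime divisor $D\subset T$,
put
$$
z_D=\pr\,\varphi_*\dv\big(\partial_D(g,s)\big)\in\Ch_0(Y^\circ).
$$
By \eqref{eq surface reciprocity}, we have $\sum_Dz_D=0$.

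Since $q$ is finite, the generic fiber of $T\to\A^1_L$ is the
normalization $\tilde C$ of $C$. The divisors $D$ that dominate
$\A^1_L$ are the closures of the closed points $p\in\tilde C$. For
such a divisor, $\partial_D(g,s)=(s|_D)^{\ord_p(g)}$. If $P\in C$ is
the image of $p$, then the normalization of $D$ is finite over $T_P$
of degree $[\kappa(p):\kappa(P)]$. Hence
$$
z_D=\ord_p(g)\,[\kappa(p):\kappa(P)]\,\rho(P).
$$
These terms add up to $\rho(\dv(g))$. So it is enough to show that
$z_D=0$ when $D$ lies over a closed point of $\A^1_L$. If that point
is not $s=0$, this follows from the definition of $\pr$. Assume that
$D$ lies over $s=0$.

\textit{Case 1}: $f$ vanishes identically on $D$. Then $\varphi$
restricts to a finite map $D\to Y^\circ$. The push-forward of a
principal divisor on $D$ is rationally equivalent to zero on
$Y^\circ$, so $z_D=0$.

\textit{Case 2}: $f$ does not vanish identically on $D$. Then $f$ is
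nonzero in the function field of $C$. Hence so is $y$, and
$s=-f/y^2$ in this field. As $\ord_D(f)=0$, we get
$$
\partial_D(g,s)=(-f|_D)^{\ord_D(g)}\cdot\partial_D(g,y)^{-2}.
$$
The second factor contributes twice a cycle. Therefore $z_D$ is a
multiple of the class of $\varphi_*\dv(f|_D)$. This cycle is
supported on $Y^\circ$, and it represents the image of $\varphi_*[D]$
under the Gysin map $\CH_1(\A^n_L)\to\CH_0(Y^\circ)$ of
\cite[\S2.6]{fulton}. Since $n\geq2$, we have $\CH_1(\A^n_L)=0$. Thus
$z_D=0$.
\end{proof}

\section{Split pairs}
Throughout this section, $K$ is an infinite field and $L$ denotes an
arbitrary extension of $K$.

\subsection{Families of zero-cycles}
Let $U$ be a smooth variety of dimension $d$ and $Z$ a projective
scheme, both over $K$. We allow $Z$ to be singular.

\begin{defn}
A \textit{family of zero-cycles on $Z$ parameterized by $U$} is an
element $\Gamma\in\Ch_d(U\times Z)$. Its \textit{value} at
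$x\in U(L)$ is $\Gamma(x)=x^!\Gamma_L\in\Ch_0(Z_L)$, where $x^!$ is
the refined Gysin map of the regular embedding
$x:\mathrm{Spec}\,L\to U_L$.
\end{defn}

The formal properties of Gysin maps \cite[Chapter 6]{fulton} show
that values are compatible with field extensions and with
push-forward along morphisms $Z\to Z'$. The constant family
$U\times z$ has value $z_L$, and the graph of a morphism $h:U\to Z$
has value $[h(x)]$. If $h:U'\to U$ is a morphism of smooth varieties,
then $h^!\Gamma$ is a family parameterized by $U'$, and
$(h^!\Gamma)(x)=\Gamma(h(x))$.

Recall that $R$-equivalence on $U(L)$ is generated by the relations
$h(a)\sim h(b)$, where $h:\PP^1_L\dashrightarrow U_L$ is a rational
map defined at $a,b\in\PP^1(L)$. The next lemma is standard.

\begin{lem}\label{lem families}
(i) Every element of $\Ch_0(Z_{K(U)})$ is of the form
$\Gamma(\delta_U)$. Two families with the same value at $\delta_U$
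have the same value at every $x\in U(L)$.

(ii) If $x,x'\in U(L)$ are $R$-equivalent, then
$\Gamma(x)=\Gamma(x')$.

(iii) Let $\Gamma$ be a family on $Z_{K(s)}$ parameterized by
$U_{K(s)}$. Then there is a family $\Theta$ on $Z$ parameterized by
$U$ such that $\Theta(x)=\spe\,\Gamma(x_{L(s)})$ for all $L$ and all
$x\in U(L)$.
\end{lem}

\begin{proof}
(i) The class $\Gamma(\delta_U)$ is the restriction of $\Gamma$ to
the generic fiber of $U\times Z\to U$. Taking closures proves the
first statement. If $\Gamma(\delta_U)=0$, then by the localization
sequence $\Gamma$ is represented by a cycle supported on $D\times Z$,
for some proper closed subset $D\subset U$. Let $x\in U(L)$. Choose a
nonzero function near $x$ that vanishes on $D_L$. As $L$ is infinite,
there is a tangent vector at $x$ on which the leading form of this
function is nonzero. A smooth curve $C\subset U_L$ through $x$ in
that direction is not contained in $D_L$. After shrinking $C$, we may
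assume that $C\cap D_L\subset\{x\}$ and that $x$ is a principal
divisor on $C$. The pull-back of $\Gamma$ to $C\times Z_L$ is then
supported on the principal divisor $\{x\}\times Z_L$. Its
intersection with that divisor is zero, so $\Gamma(x)=0$.

(ii) Pull $\Gamma$ back to the domain of $h$ and extend the result to
a one-cycle on $\PP^1_L\times Z_L$. The fibers of this cycle over any
two rational points are rationally equivalent.

(iii) Extend $\Gamma$ to a family $\bar\Gamma$ parameterized by
$U\times\A^1$, and let $\Theta$ be its pull-back to $U\times\{0\}$.
The pull-back of $\bar\Gamma_L$ to $\{x\}\times\A^1$ extends
$\Gamma(x_{L(s)})$. Hence both sides are equal to $\bar\Gamma(x,0)$.
\end{proof}

\begin{cor}\label{cor diagonal}
Let $X$ be a smooth projective variety of dimension $n$ over $K$.

(i) If $X$ has a decomposition of the diagonal modulo $2$, then any
two points of $X(L)$ have the same class in $\Ch_0(X_L)$.

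(ii) If $X$ is stably rational or retract rational, or if there is a
dominant rational map $\PP^n\dashrightarrow X$ of odd degree, then
$X$ has a decomposition of the diagonal modulo $2$.
\end{cor}

\begin{proof}
For (i), apply Lemma \ref{lem families}(i) to the diagonal and a
constant family. In each case of (ii), there are a dense open subset
$V$ of an affine space, a morphism $h:V\to X$, an extension $L/K(X)$
of odd degree and a point $v\in V(L)$ with $h(v)=\delta_X$. Pick
$v_0\in V(K)$. Joining $v$ to $v_0$ by a line gives
$[\delta_X]=[h(v_0)]$ in $\Ch_0(X_L)$. Now push forward to
$X_{K(X)}$.
\end{proof}

\subsection{Cubics with an Eckardt point}
Let $X$ be a geometrically integral hypersurface of degree at least
$2$ in a projective space over $K$, and let $j:Y\to X$ be a
hyperplane section. By the Jacobian criterion, $Y^\sm\subset X^\sm$.

\begin{defn}\label{defn split}
The pair $(X,Y)$ \textit{splits} if there is a family $\Gamma$ of
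zero-cycles on $Y$, parameterized by $X^\sm$, such that
$$
j_*\Gamma(y)=j_*[y]\quad\text{in }\Ch_0(X_L)
$$
for all $L/K$ and all $y\in Y^\sm(L)$.
\end{defn}

Informally, the condition reads $j\circ\Gamma\circ j=j$. It is
preserved by field extensions. It holds when $j$ has a left inverse
or a right inverse on zero-cycles, and also when $j$ is constant on
them.

Now let $n\geq 2$, and let $f\in K[x_0,\ldots,x_n]$ be a cubic form
that defines a geometrically integral hypersurface $Y\subset\PP^n_K$.
Let $i:S\to Y$ be the hyperplane section $x_n=0$, and put
$$
X=\{f+s\,x_nx_{n+1}^2=0\}\subset\PP^{n+1}_{K(s)}.
$$
Then $X$ is geometrically integral, by Eisenstein's criterion at $f$.
Its hyperplane section $x_{n+1}=0$ is $j:Y_{K(s)}\to X$. The point
$o=(0:\cdots:0:1)$ is a smooth point of $X$, and the section $x_n=0$
of $X$ is the cone over $S$ with vertex $o$. In other words, $o$ is
an Eckardt point.

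\begin{thm}\label{thm descent}
Assume that the pair $(X,Y_{K(s)})$ splits over $K(s)$.

(i) There is a family $\Gamma'$ of zero-cycles on $S$, parameterized
by $Y^\sm$, such that
$$
[y]-i_*\Gamma'(y)=[y']-i_*\Gamma'(y')\quad\text{in }\Ch_0(Y_L)
$$
whenever $y,y'\in Y^\sm(L)$ become $R$-equivalent in $X^\sm(L(s))$.

(ii) If $S^\sm(K)\neq\emptyset$, then the pair $(Y,S)$ splits over
$K$.
\end{thm}

\begin{proof}
Let $\Gamma$ split $(X,Y_{K(s)})$. Pull it back to $Y^\sm_{K(s)}$ and
apply Lemma \ref{lem families}(iii). This gives a family $\Theta$ on
$Y$, parameterized by $Y^\sm$, with
\begin{equation}\label{eq theta}
\Theta(y)=\spe\,\Gamma(y_{L(s)}),\qquad y\in Y^\sm(L).
\end{equation}
Take $M=K(Y)$ and $\delta=\delta_Y$. The class
$$
z=[\delta_{M(s)}]-\Gamma(\delta_{M(s)})\in\Ch_0(Y_{M(s)})
$$
satisfies $j_*z=0$. In the chart $x_n=1$, the hypersurfaces $Y_M$ and
$X_{M(s)}$ are the $Y^\circ$ and $X^\circ$ of Section 2, taken over
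the field $M$. By Proposition \ref{prop fixed locus}, the class
$\spe(z)=[\delta]-\Theta(\delta)$ restricts to zero on
$Y_M\setminus S_M$. So it lies in the image of $\Ch_0(S_M)$. By Lemma
\ref{lem families}(i), there is a family $\Gamma'$ on $S$,
parameterized by $Y^\sm$, such that
\begin{equation}\label{eq gamma prime}
\Theta(y)=[y]-i_*\Gamma'(y)
\end{equation}
for $y=\delta$, and then for all $y\in Y^\sm(L)$. Statement (i)
follows from \eqref{eq theta}, \eqref{eq gamma prime} and Lemma
\ref{lem families}(ii) applied to $\Gamma$.

For (ii), fix $y_0\in S^\sm(K)$. Every $y\in S^\sm(L)$ is a smooth
point of $X$ and is joined to $o$ by a line on $X$. Hence $y$ and
$y_0$ are $R$-equivalent in $X^\sm(L(s))$. Let $\Gamma''$ be the sum
of $\Gamma'$ and the constant family with value
$[y_0]-\Gamma'(y_0)\in\Ch_0(S)$. Then (i) gives
$i_*\Gamma''(y)=i_*[y]$ for all $y\in S^\sm(L)$.
\end{proof}

\section{Cubic hypersurfaces}
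For $n\geq 0$ and an element $c$ of a field, we set
$$
F_n(c;x_0,\ldots,x_{n+1})=c\,x_0^3+\sum_{i=0}^{n}x_ix_{i+1}^2,
\qquad X_n(c)=\{F_n=0\}\subset\PP^{n+1}.
$$
The hyperplane section $x_{n+1}=0$ of $X_n(c)$ is $X_{n-1}(c)$. Let
$e_0,\ldots,e_{n+1}$ be the coordinate points.

\begin{lem}\label{lem smooth}
(i) The points $e_1,\ldots,e_{n+1}$ are smooth points of $X_n(c)$.

(ii) If $c\neq0$ and $n\geq1$, then $X_n(c)$ is geometrically
integral.

(iii) In characteristic different from $2$, the cubic $X_n(c)$ is
smooth for $c\neq0$, and $e_0$ is the only singular point of
$X_n(0)$.
\end{lem}

\begin{proof}
Statement (i) holds because $\partial F_n/\partial x_{i-1}$ equals
$1$ at $e_i$. For (ii), regard $F_n$ as a polynomial in $x_{n+1}$ and
use Eisenstein's criterion, at $x_0$ if $n=1$ and at $F_{n-1}$ if
$n\geq2$. For (iii), take a singular point and let $x_i$ be its last
nonzero coordinate. If $i\geq1$, then $\partial F_n/\partial x_i=0$
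gives $x_{i-1}=0$, and then $\partial F_n/\partial x_{i-1}=x_i^2$ is
nonzero. So the point is $e_0$, which lies on $X_n(c)$ only when
$c=0$.
\end{proof}

We will rescale the coordinates as follows. For $r\geq1$, put
\begin{equation}\label{eq weights}
a_i=2^{r-i}\cdot\frac{2^i-(-1)^i}{3},\qquad 0\leq i\leq r.
\end{equation}
These are integers, with $a_0=0$, with $a_i>0$ for $i>0$, and with
$a_r$ odd. They satisfy $a_i+2a_{i+1}=2^r$. Hence
\begin{equation}\label{eq scaling}
F_{r-1}(s^{2^r}u;\,s^{a_0}x_0,\ldots,s^{a_r}x_r)
=s^{2^r}F_{r-1}(u;\,x_0,\ldots,x_r).
\end{equation}
Since $a_r$ is odd, $b=(2^r+1-a_r)/2$ is an integer, and
\begin{equation}\label{eq twist}
\begin{split}
F_r(s^{2^r}u;\,&s^{a_0}x_0,\ldots,s^{a_r}x_r,s^bx_{r+1})\\
&=s^{2^r}\big(F_{r-1}(u;\,x_0,\ldots,x_r)+s\,x_rx_{r+1}^2\big).
\end{split}
\end{equation}

The induction ends on a plane curve. The fact needed there is proved
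in Section 5.

\begin{lem}\label{lem curve}
Let $k$ be a field and $u$ an indeterminate. On the curve $X_1(u)$
over $k(u)$, we have $[e_1]\neq[e_2]$ in $\Ch_0(X_1(u))$.
\end{lem}

\begin{prop}\label{prop nonsplit}
Let $k$ be a field, $c$ an indeterminate and $n\geq2$. Then the pair
$(X_n(c),X_{n-1}(c))$ does not split over $k(c)$.
\end{prop}

\begin{proof}
Suppose that it splits. Put $K=k(u)$, and embed $k(c)$ into $K(s)$ by
$c\mapsto s^{2^n}u$. By \eqref{eq twist} with $r=n$, the pair becomes
isomorphic over $K(s)$ to the pair $(X,Y_{K(s)})$ of Theorem
\ref{thm descent}, where
$$
Y=X_{n-1}(u),\qquad S=X_{n-2}(u).
$$

First let $n=2$. Then $X$ has equation
$ux_0^3+x_0x_1^2+x_1x_2^2+sx_2x_3^2=0$, and it contains the conic
$$
(\lambda:\mu)\longmapsto(0:\lambda^2:-s\mu^2:\lambda\mu).
$$
This conic passes through the smooth points $e_1$ and $e_2$. By
Theorem \ref{thm descent}(i),
$$
[e_1]-[e_2]=i_*\big(\Gamma'(e_1)-\Gamma'(e_2)\big)
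\quad\text{in }\Ch_0(Y).
$$
The scheme $S$ is finite. As $Y$ is geometrically integral,
$\kappa(p)\otimes_KK(Y)$ is a field for each $p\in S$. So
$\Ch_0(S)\to\Ch_0(S_{K(Y)})$ is surjective. By Lemma
\ref{lem families}(i), the family $\Gamma'$ has the same values as a
constant family. We get $[e_1]=[e_2]$, which contradicts Lemma
\ref{lem curve}.

Now let $n\geq3$. Since $e_1\in S^\sm(K)$, Theorem
\ref{thm descent}(ii) shows that $(X_{n-1}(u),X_{n-2}(u))$ splits
over $k(u)$. This is impossible by induction on $n$.
\end{proof}

\begin{cor}\label{cor specialization}
Let $A$ be a discrete valuation ring whose residue field is a
rational function field $k(c)$, and let $n\geq2$. Let $X$ be a smooth
cubic hypersurface over $\Frac A$, defined by a form over $A$ that
reduces to $F_n(c;x)$. Then $X$ has no decomposition of the diagonal
modulo $2$.
\end{cor}

\begin{proof}
Let $\mathcal X\subset\PP^{n+1}_A$ be the given model. Its special
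fiber $X_n(c)$ is integral. Let $M$ be the function field of this
fiber and $\delta$ its generic point. The completed local ring $A'$
of $\mathcal X$ at $\delta$ is a complete discrete valuation ring
with residue field $M$. By Hensel's lemma, the smooth points
$\delta,e_1\in X_n(c)(M)$ lift to $\mathcal X(A')$.

Suppose that $X$ has a decomposition of the diagonal modulo $2$. By
Corollary \ref{cor diagonal}(i), the two lifts have the same class in
$\Ch_0(X_{\Frac A'})$. Specialization over $A'$
\cite[\S20.3]{fulton} gives $[\delta]=[e_1]$ in $\Ch_0(X_n(c)_M)$. By
Lemma \ref{lem families}(i), every smooth point of $X_n(c)$, over any
extension field, then has class $[e_1]$. So the constant family $e_1$
splits the pair $(X_n(c),X_{n-1}(c))$. This contradicts Proposition
\ref{prop nonsplit}.
\end{proof}

\begin{thm}\label{thm main}
Let $R$ be a discrete valuation ring with fraction field $K$ and
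maximal ideal $\mathfrak m$, and let $n\geq2$. Let
$F\in R[x_0,\ldots,x_{n+1}]$ be a cubic form such that

(a) $F\equiv x_0x_1^2+x_1x_2^2+\cdots+x_nx_{n+1}^2$ modulo
$\mathfrak m$;

(b) the coefficient of $x_0^3$ in $F$ generates $\mathfrak m$;

(c) the hypersurface $X=\{F=0\}\subset\PP^{n+1}_K$ is smooth.

\noindent Then $X$ has no decomposition of the diagonal modulo $2$.
In particular, $X$ is neither stably rational nor retract rational
over $K$, and every dominant rational map $\PP^n_K\dashrightarrow X$
has even degree.
\end{thm}

\begin{proof}
Let $\pi$ be the coefficient of $x_0^3$, and let $k=R/\mathfrak m$.
We can write $F=F_n(\pi;x)+\pi G$, where $G$ has coefficients in $R$
and does not involve the monomial $x_0^3$. Put $N=2^{n+1}$ and
$$
R_1=R[u]_{(\pi)},\qquad A=R_1[s]/(s^N-\pi/u).
$$
The ring $R_1$ is a discrete valuation ring with residue field
$k(u)$, and $s^N-\pi/u$ is an Eisenstein polynomial. So $A$ is a
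discrete valuation ring with uniformizer $s$ and the same residue
field. Take the weights \eqref{eq weights} with $r=n+1$. Since
$\pi=s^Nu$, equation \eqref{eq scaling} gives
$$
s^{-N}F(s^{a_0}x_0,\ldots,s^{a_{n+1}}x_{n+1})
=F_n(u;x)+u\,G(s^{a_0}x_0,\ldots,s^{a_{n+1}}x_{n+1}).
$$
The last term is divisible by $s$, because $a_i>0$ for $i>0$. By
Corollary \ref{cor specialization}, the cubic $X_{\Frac A}$ has no
decomposition of the diagonal modulo $2$. Hence neither does $X$. The
other statements follow from Corollary \ref{cor diagonal}(ii).
\end{proof}

\begin{cor}\label{cor existence}
Let $K$ be a field with a nontrivial discrete valuation. For every
$n\geq2$, there is a smooth cubic hypersurface of dimension $n$ over
$K$ which has a rational point and is unirational, but is neither
stably rational nor retract rational. If $\mathrm{char}\,K\neq2$ and
$\pi$ is a uniformizer, one can take $X_n(\pi)$.
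\end{cor}

\begin{proof}
If $\mathrm{char}\,K\neq2$, then $X_n(\pi)$ is smooth and contains
$e_1$, by Lemma \ref{lem smooth}. In general, consider the forms
$F_n(\pi;x)+\pi^2G$, where $G$ is a cubic form over the valuation
ring with $G(e_1)=0$. The valuation ring is infinite, so these forms
are Zariski dense among the cubic forms that vanish at $e_1$. Hence
one of them is smooth. Theorem \ref{thm main} applies in both cases,
and unirationality follows from \cite{kollar}.
\end{proof}

\begin{cor}\label{cor pencil}
Let $n\geq2$, and let $P,Q\in\C[x_0,\ldots,x_{n+1}]$ be cubic forms
whose coefficients are algebraically independent over $\Q$. Then the
cubic $P+tQ=0$ over $\C(t)$ has no decomposition of the diagonal
modulo $2$, and so it is not retract rational.
\end{cor}

\begin{proof}
All such pairs $(P,Q)$ are conjugate under $\mathrm{Aut}(\C)$. So we
may take
$$
P=F_n(0;x)+\tau P',\qquad Q=x_0^3+\tau Q',
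$$
where $\tau$ and the coefficients of $P'$ and $Q'$ are algebraically
independent. A decomposition over $\C(t)$ would be defined over
$k'(t)$, for some finitely generated field $k'\subset\C$ containing
these numbers. Extend the $\tau$-adic valuation of the field that
they generate to a discrete valuation of $k'$, with residue field
$k$. Its Gauss extension to $k'(t)$ has residue field $k(t)$, and
$P+tQ$ reduces to $F_n(t;x)$. This contradicts Corollary
\ref{cor specialization}.
\end{proof}

\section{Proof of Lemma \ref{lem curve}}
We use the classical $2$-descent homomorphism, in a form that is also
valid in characteristic $2$. Put $K=k(u)$ and $E=X_1(u)$. In the
coordinates $x=x_0/x_1$ and $y=x_2/x_1$, the curve $E$ is given by
$$
y^2=-x(1+ux^2).
$$
The point $e_1$ is the origin, and $e_2$ is the only point at
infinity. Both are smooth points. On their complement we can solve
for $u=-(x+y^2)/x^3$, so the coordinate ring of the complement is a
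localization of $k[x,x^{-1},y]$. Hence $E$ is a regular projective
curve.

For each closed point $p\in E$, we write $x=\varepsilon_ph_p^2$ in
$K(E)$, with $\varepsilon_p$ a unit at $p$. If $p\neq e_1,e_2$, we
take $\varepsilon_p=x$. At the two remaining points, we take
$$
\varepsilon_{e_1}=\frac{x}{y^2}=\frac{-1}{1+ux^2},\qquad
\varepsilon_{e_2}=\frac{x^3}{y^2}=\frac{-1}{u+x^{-2}}.
$$
As $x$ has a zero at $e_1$ and a pole at $e_2$, these are units with
values $-1$ and $-1/u$ respectively. Define
$$
\chi:Z_0(E)\to K^*/K^{*2},\qquad
\chi(p)=N_{\kappa(p)/K}\big(\varepsilon_p(p)\big).
$$
For $g\in K(E)^*$, we have
$$
\partial_p(g,x)=\varepsilon_p(p)^{\ord_p(g)}\,\partial_p(g,h_p)^2.
$$
So \eqref{eq weil reciprocity} gives $\chi(\dv(g))=1$, and $\chi$
factors through $\Ch_0(E)$. Finally, $\chi(e_1)/\chi(e_2)=u$ is not a
square in $k(u)$. Hence $[e_1]\neq[e_2]$. \qed

\section{Cubic bundles}
In this section the ground field is $\C$. We fix integers $m\geq2$,
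$n\geq2$ and $d\geq m+2$. A hypersurface of bidegree $(d,3)$ in
$\PP^m\times\PP^{n+1}$ is fibered over $\PP^m$ in cubics of dimension
$n$. We will degenerate it to a union of two components, as in
\cite{no}, and apply Theorem \ref{thm main} to their intersection.

Let $z_0,\ldots,z_m$ be the coordinates on $\PP^m$. Choose a smooth
hypersurface $Z=\{g=0\}\subset\PP^m$ of degree $d-1$ through
$p=(1:0:\cdots:0)$. Since $d-1\geq m+1$, the variety $Z$ is not
uniruled. For general cubic forms $G_1,\ldots,G_m$ in
$x_0,\ldots,x_{n+1}$, put
$$
G=z_0F_n(0;x)+\sum_{i=1}^mz_iG_i,\qquad V=\{G=0\},\qquad
W=V\cap(Z\times\PP^{n+1}).
$$

\begin{lem}\label{lem strata}
The schemes $V$ and $W$ are smooth varieties. The variety $V$ is
rational, and $W$ is not stably birational to $Z$.
\end{lem}

\begin{proof}
By Bertini's theorem, $V$ and $W$ are smooth away from
$\{p\}\times X_n(0)$. By Lemma \ref{lem smooth}(iii), the only point
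of this locus that needs checking is $(p,e_0)$. There the
differential of $G$ is $\sum G_i(e_0)\,dz_i$, which is nonzero on
$T_pZ$ for general $G_i$. So $V$ and $W$ are smooth. They are ample
divisors in $\PP^m\times\PP^{n+1}$ and $Z\times\PP^{n+1}$
respectively, hence connected. As $G$ is linear in the $z_i$, the
variety $V$ is rational.

The generic fiber $W_\eta$ of $W\to Z$ is a smooth cubic over
$\C(Z)$. The order of vanishing at $p$ is a discrete valuation of
$\C(Z)$. The functions $z_i/z_0$ with $i\geq1$ vanish at $p$, and
$\sum G_i(e_0)z_i/z_0$ vanishes to order exactly one. So $G/z_0$
satisfies the hypotheses of Theorem \ref{thm main}, and $W_\eta$ is
not stably rational over $\C(Z)$.

Suppose that $W\times\PP^a$ is birational to $Z\times\PP^b$. On both
sides, the projection to $Z$ has rationally connected general fibers
and a base that is not uniruled. So both projections are maximal
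rationally connected fibrations. By the uniqueness of such
fibrations, the birational map covers a birational automorphism of
$Z$. Then $W_\eta\times\PP^a$ is rational over $\C(Z)$, a
contradiction.
\end{proof}

We need two results of J.~Nicaise and E.~Shinder \cite{ns}; see also
\cite{no}. First, consider a proper strictly semistable family over
$\C[[t]]$ whose special fiber has two components $E_1,E_2$ with
connected intersection. If the geometric generic fiber is stably
rational, then
\begin{equation}\label{eq volume}
[E_1]+[E_2]-[E_1\cap E_2]=[\mathrm{Spec}\,\C]
\end{equation}
in the free abelian group on stable birational classes. Second, in a
smooth proper family over an irreducible complex variety, if one
geometric fiber is not stably rational, then a very general fiber is
not stably rational.

\begin{thm}\label{thm bundles}
Let $m\geq2$, $n\geq2$ and $d\geq m+2$. Then a very general complex
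hypersurface of bidegree $(d,3)$ in $\PP^m\times\PP^{n+1}$ is not
stably rational.
\end{thm}

\begin{proof}
Let $H$ be a general form of bidegree $(d,3)$, and consider the
family $gG+tH=0$ over $\C[[t]]$. Its special fiber is the union of
$Z\times\PP^{n+1}$ and $V$, which meet transversally along $W$. The
family is strictly semistable away from the locus $t=g=G=H=0$. Along
that locus, $g$, $G$ and $H$ are part of a system of local
coordinates on $\PP^m\times\PP^{n+1}$.

Blow up the Weil divisor $t=g=0$. In the chart $t=gt'$ we have
$G=-t'H$, and in the chart $g=tg'$ we have $H=-g'G$. So the new
family is strictly semistable. The two components of its special
fiber are birational to $Z\times\PP^{n+1}$ and $V$, and their
intersection is isomorphic to $W$. If the geometric generic fiber
were stably rational, then \eqref{eq volume} and the rationality of
$V$ would give $[Z]=[W]$. This contradicts Lemma \ref{lem strata}.
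Thus one smooth geometric fiber of the universal hypersurface of
bidegree $(d,3)$ is not stably rational, and the theorem follows.
\end{proof}

\begin{rmk}
(a) Over a number field, conditions (a) and (b) of Theorem
\ref{thm main} are congruences modulo the square of one prime ideal.
So the theorem applies to a positive proportion of the cubic forms in
$n+2$ variables with integral coefficients.

(b) Over $\C$, the group of $2^{n+1}$-th roots of unity acts on
$X_n(1)$ by $x_i\mapsto\zeta^{a_i}x_i$, with the weights
\eqref{eq weights} for $r=n+1$. By \eqref{eq scaling}, the cubic
$X_n(c)$ over $\C(c)$ is a twist of $X_n(1)$ by this action. Twists
of a stably linearizable action are stably rational (see \cite{kt}).
Hence this action is not stably linearizable for $n\geq2$, although
it has fixed points.

(c) Our argument does not decide the stable rationality of cubic
hypersurfaces over algebraically closed fields or finite fields. In
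particular, $X_n(\pi)$ becomes isomorphic to $X_n(1)$ once a
$2^{n+1}$-th root of $\pi$ is adjoined, and we prove nothing about
the stable rationality of the complex variety $X_n(1)$.
\end{rmk}

\end{document}
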